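\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\M}{\mathsf M}
\newcommand{\K}{\mathsf K}
\newcommand{\st}{\mathcal M}
\newcommand{\alb}{\mathsf a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\C}{\mathbb C}
\newcommand{\fm}{\mathbf R\mathcal S}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}
\baselineskip=16pt
\title[Strange duality for abelian surfaces]{Strange duality for abelian surfaces and Mukai vectors of arbitrary divisibility}
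\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strange duality over every complex abelian surface for all orthogonal Mukai vectors of positive square, primitive or not, using a Bridgeland stability condition attached to the pair. For moduli spaces of Gieseker semistable sheaves, we compute the rank of the duality maps and decide exactly when they are isomorphisms. In particular, the maps can be nonzero without being isomorphisms.
\end{abstract}
\maketitle

\section{Introduction}

Marian and Oprea \cite{MO1} attached three strange duality maps to a pair of orthogonal primitive Mukai vectors on an abelian surface, and conjectured that each map is an isomorphism or zero. In \cite{MO2} they proved two of the isomorphisms for certain sheaves of fiber degree $1$ on a product of elliptic curves. We determine the behavior of all three maps on any abelian surface. We allow non-primitive vectors, whose moduli spaces are singular.

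\subsection{The duality maps}
Let $(X,H)$ be a polarized complex abelian surface. Put $d_v=\frac12\langle v,v\rangle$, and fix Mukai vectors $v,w$ with
\begin{equation}\label{hyp}
\chi(v\cdot w)=0,\qquad d_v>0,\qquad d_w>0,\qquad c_1(v\cdot w)\cdot H>0.
\end{equation}
When $v,w$ are Chern characters of sheaves, let $\mathfrak M_v,\mathfrak M_w$ be the moduli spaces of $H$-semistable sheaves. We always take $H$ generic: the stable factors of these sheaves have Mukai vectors proportional to $v$, respectively $w$. The line bundle $\Theta=\det\mathbf R\Gamma(V\otimes^{\mathbf L}W)^{-1}$ on $\mathfrak M_v\times\mathfrak M_w$ has a canonical section $\theta$, which vanishes where $V\otimes^{\mathbf L}W$ has cohomology.

After a choice of base points, each moduli space maps to $A=X\times\widehat X$ by
$$\alb(V)=(\det\fm(V),\,\det V),$$
where $\fm$ is the Fourier-Mukai transform. One has
\begin{equation}\label{split}
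\Theta=(\Theta_w\boxtimes\Theta_v)\otimes(\alb\times\alb)^*\mathcal P
\end{equation}
for a Poincar\'e bundle $\mathcal P$ on $A\times A$; see Lemma \ref{theta}. For an abelian subvariety $B\subset A$, let $B^\perp$ be its annihilator under $\mathcal P$, and let $\mathfrak M_v^B=\alb^{-1}(B)$. Then $\theta$ induces
$$\mathsf D_B:H^0(\mathfrak M_v^B,\Theta_w)^\vee\to H^0(\mathfrak M_w^{B^\perp},\Theta_v).$$
The maps $\mathsf D^+$, $\mathsf D^-$ and $\mathsf D$ of \cite{MO1} correspond to $B=X\times0$, $B=0\times\widehat X$ and $B=0$.

\subsection{Results}
The pair $(v,w)$ determines a Bridgeland stability condition $\sigma$ with central charge $\langle-v+iw^\vee,\,\cdot\,\rangle$. Let $\M_v$ be the moduli space of $\sigma$-semistable complexes of class $v$ and phase $1$. Let $\M_w$ be the moduli space of complexes of class $w$ whose derived duals are $\sigma$-semistable of phase $\frac12$. The maps $\mathsf D_B$ are defined for these spaces in the same way.

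\begin{theorem}\label{t1}
For all $v,w$ satisfying \eqref{hyp} and all abelian subvarieties $B\subset A$, the map
$$\mathsf D_B:H^0(\M_v^B,\Theta_w)^\vee\to H^0(\M_w^{B^\perp},\Theta_v)$$
is an isomorphism. The ranks of $\mathsf D$ and $\mathsf D^\pm$ are
$$\nu(d_v,d_w):=\frac{d_v^2}{d_v+d_w}\binom{d_v+d_w}{d_v}\qquad\text{and}\qquad\frac{\chi(L^\pm)}{d_v+d_w}\binom{d_v+d_w}{d_v},$$
where $c_1(L^+)=c_1(v\cdot w)$ and $c_1(L^-)=c_1(\widehat v\cdot\widehat w)$.
\end{theorem}

Here $\sigma$ may lie on walls for either vector. For Gieseker stability, the answer is governed by isotropic vectors. Let
$$h_v=\chi(v\cdot e^{lH})\,e^{mH}-\chi(v\cdot e^{mH})\,e^{lH},$$
the class which polarizes $\mathfrak M_v$ for $l\gg m\gg0$. For $k=1,2$, let $\mathcal E_k(v,w)$ be the set of Mukai vectors $e$ with
$$\langle e,e\rangle=0,\qquad\langle e,v\rangle=k,\qquad\chi(e\cdot w)\,\chi(e\cdot h_v)<0\ \text{ for }l\gg m\gg0.$$
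If $d_v=1$, we set $\mathcal E_2(v,w)=\emptyset$ instead.

\begin{theorem}\label{t2}
Let $v,w$ be Chern characters of sheaves satisfying \eqref{hyp}, let $H$ be generic, and let $B\subset A$ be an abelian subvariety. Consider $\mathsf D_B$ for the Gieseker spaces $\mathfrak M_v,\mathfrak M_w$.
\begin{itemize}
\item[(i)] If $\mathcal E_1(v,w)$ or $\mathcal E_1(w,v)$ is nonempty, then $\mathsf D_B=0$.
\item[(ii)] If both are empty, then $\mathsf D_B$ has the same rank as in Theorem \ref{t1}.
\item[(iii)] In case (ii), $\mathsf D_B$ is an isomorphism if and only if
$$|\chi(e\cdot w)|=1\ \text{ for all }e\in\mathcal E_2(v,w),\qquad|\chi(e\cdot v)|=1\ \text{ for all }e\in\mathcal E_2(w,v).$$
\end{itemize}
\end{theorem}

The set $\mathcal E_k(v,w)$ is empty unless the divisibility of $v$ divides $k$. This gives the following.

\begin{corollary}
If neither $v$ nor $w$ is primitive, then $\theta\neq0$. If each is divisible by some integer $\geq3$, then all the maps $\mathsf D_B$ of Theorem \ref{t2} are isomorphisms.
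\end{corollary}

On the other hand, Conjecture 1 of \cite{MO1} is false as stated.

\begin{example}
Let $\mathrm{NS}(X)=\mathbb ZH$ with $H^2=4$, and take
$$v=(2,H,-2),\qquad w=(8,3H,2),\qquad d_v=6,\quad d_w=2.$$
Both vectors are primitive and pair evenly with every Mukai vector, so both sets $\mathcal E_1$ are empty. For $e=(1,0,0)$ we have $\langle e,v\rangle=2$ and $\chi(e\cdot w)=2$. The coefficient of $l^2$ in $\chi(e\cdot h_v)$ is $4-8m<0$, so $e\in\mathcal E_2(v,w)$. Thus $\mathsf D^+,\mathsf D^-,\mathsf D$ are neither zero nor isomorphisms. The rank of $\mathsf D$ is $126$, while by Lemmas \ref{mono} and \ref{jump} its source has dimension at least $\nu(6,8)=7722$.
\end{example}

We do not treat the isotropic cases $d_vd_w=0$.

\subsection{Comparison}
Theorems 2 and 3 of \cite{MO2} concern product surfaces, fiber degree $1$ and ranks at least $3$. They assume equal ranks for $\mathsf D^+$ and equal Euler characteristics for $\mathsf D^-$. Bolognese, Marian, Oprea and Yoshioka \cite{BMOY} proved that $\mathsf D$ is an isomorphism in rank one, for products in fiber degree $1$ and ranks at least $2$, and for generic surfaces when $c_1(v)=c_1(w)=H$ and $\chi(v),\chi(w)<0$. All these vectors are primitive, and the proofs go through Hilbert schemes of points. The criterion of Theorem \ref{t2} does not involve $B$, so the three versions of the duality are equivalent. In particular, in view of \cite{BMOY}, both equality assumptions of \cite{MO2} can be dropped.

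Our proof constructs an inverse to the duality map from residues along a curve of extensions $U\to W^\vee\to V$, with $U$ fixed. This curve takes the place of the finite sets of subbundles used over curves by Belkale \cite{Be} and Marian-Oprea \cite{MO3}. Several other ideas are borrowed. The Fourier-Mukai formulation of strange duality is due to Popa \cite{P} and Oprea \cite{O}. The role of isotropic vectors with $\langle e,v\rangle=1,2$ in wall-crossing is known from \cite{MYY,Y2,BM2}, and wall-crossing was used to count theta functions in \cite{BMOY}. The isotropic subvarieties of Section \ref{s3} are close to Voisin's triangle varieties \cite{V}.

\section{Moduli spaces of complexes}

\subsection{Setting}\label{setting}
The algebraic Mukai lattice has signature $(2,\rho(X))$, and $\langle\mathrm{ch}\,E,\mathrm{ch}\,F\rangle=-\chi(E,F)$. We write
$$c^2=\langle c,c\rangle,\qquad p(c)=\tfrac12c^2+1,\qquad\lambda(E,F)=\det\RHom(E,F)^{-1}.$$
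The last notation is also used for families. For $v^2>0$, set
$$\Pos(v)=\{y\in v^\perp\otimes\mathbb R:\ y^2>0,\ c_1(v\cdot y^\vee)\cdot H>0\}.$$
Since $c_1(v\cdot y^\vee)^2=\rk(v)^2y^2+\rk(y)^2v^2>0$, this is one component of the cone $y^2>0$. It is the one for which $-v+iy$ is oriented like $e^{iH}$. By \cite[\S15]{Br}, each $y\in\Pos(v)$ gives a stability condition $\sigma_y$, unique up to even shifts, with central charge
$$Z=\langle-v+iy,\,\cdot\,\rangle.$$
Stable objects have classes with $c^2\geq0$, and form a symplectic manifold of dimension $2p(c)$.

Let $\st_v(y)$ be the stack of semistable objects of class $v$ and phase $1$, with universal family $\cV$. It is of finite type and has a proper good moduli space $\M_v(y)$ \cite{T,AHH}. Every stability condition in Bridgeland's component yields one of these stacks: rotate so that $Z(v)<0$, and then deform $\mathrm{Re}\,Z$ linearly, which does not change the objects of phase $1$. For $x\in v^\perp$, we write $\lambda_x$ for $\lambda(E,\cV)$, where $E$ has class $x$.

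Call an integral class $c$ \emph{positive} if $\langle c,y\rangle=0$, $c^2\geq0$ and $\langle c,v\rangle>0$. Call $y$ \emph{generic} if $v$ is not a sum of two non-proportional positive classes. We use the following known facts.
\begin{itemize}
\item[(a)] The non-generic $y$ form a locally finite union of hyperplanes, the walls. For $y'$ near $y$, the stack $\st_v(y')$ is open in $\st_v(y)$ and contains its stable locus.
\item[(b)] For generic $y$, the space $\M_v(y)$ is nonempty and is Fourier-Mukai equivalent to a moduli space of twisted semistable sheaves \cite[Theorem 1.4]{MYY}. If $v$ is primitive, it is smooth and connected, with Albanese map $\alb$. If also $v^2\geq6$, the fibers of $\alb$ are of generalized Kummer type, and $\lambda_x$ has Beauville-Bogomolov square $x^2$. See \cite[Proposition 5.16]{MYY} and \cite{Y1,Y2}.
\item[(c)] The class $\lambda_y$ is nef, and has degree zero only on curves of $S$-equivalent objects \cite{BM1}. For generic $y$ it is ample, since the GIT polarization in (b) is some $\lambda_{y_0}$ and $\lambda_{y-\epsilon y_0}$ is still nef.
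\end{itemize}

\subsection{The structure of the moduli spaces}
We say that $y$ is of \emph{Hilbert-Chow type} if some isotropic integral class $e$ has $\langle e,v\rangle=1$ and $\langle e,y\rangle=0$.

\begin{lemma}\label{graph}
Let $v=c_1+\dots+c_m$ with $m\geq2$ and all $c_i$ positive. The graph with $\langle c_i,c_j\rangle$ edges between distinct vertices $i,j$ is connected, and its first Betti number is $p(v)-\sum p(c_i)$. If $y$ is not of Hilbert-Chow type, the graph has no bridge, and so $p(v)>\sum p(c_i)$.
\end{lemma}

\begin{proof}
A partition of the vertices gives $v=c+c'$, with $\langle c,c'\rangle$ edges between the two parts. The space $y^\perp$ is hyperbolic, so $\langle c,c'\rangle\geq\sqrt{c^2\,c'^2}$. If $\langle c,c'\rangle=0$, both classes are isotropic and $v^2=0$, which is false. If $\langle c,c'\rangle=1$, one of them is isotropic and pairs to $1$ with $v$. Finally, $p(v)-\sum p(c_i)=\sum_{i<j}\langle c_i,c_j\rangle-(m-1)$.
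\end{proof}

\begin{proposition}\label{structure}
Let $y\in\Pos(v)$.
\begin{itemize}
\item[(i)] The stack $\st_v(y)$ is a reduced local complete intersection of pure dimension $v^2+1$.
\item[(ii)] The space $\M_v(y)$ is irreducible and normal of dimension $v^2+2$, with rational singularities and trivial dualizing sheaf. For generic $y'$ near $y$, the map $\M_v(y')\to\M_v(y)$ is birational.
\item[(iii)] If $y$ is not of Hilbert-Chow type, the stable locus is dense in $\st_v(y)$, and its complement in $\M_v(y)$ has codimension at least $2$.
\item[(iv)] If $y$ is integral, $\lambda_y$ descends to an ample line bundle on $\M_v(y)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\bigoplus F_i^{\oplus m_i}$ be a polystable object, with $F_i$ of class $c_i$. Take the quiver with $p(c_i)$ loops at $i$ and $\langle c_i,c_j\rangle$ edges between $i$ and $j$. Let $\mu$ be its moment map in dimension $(m_i)$, for the group $\Gamma=\prod GL_{m_i}$. By \cite[Theorem 5.11]{D}, the map $\st_v(y)\to\M_v(y)$ is \'etale locally $[\mu^{-1}(0)/\Gamma]\to\mu^{-1}(0)/\!/\Gamma$.

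By \cite[Theorems 1.1, 1.2]{CB1}, $\mu^{-1}(0)$ is a complete intersection of dimension $\dim\Gamma+v^2+1$ if $p(v)\geq\sum p(b_j)$ for every decomposition $v=\sum b_j$ of the dimension vector. If these inequalities are strict, it is also reduced and irreducible, with simple generic point. Lemma \ref{graph} supplies the inequalities. The reduced quotient is normal with symplectic, hence rational Gorenstein, singularities \cite[Theorem 1.2]{BS}.

\emph{The Hilbert-Chow case.} The stable objects of class $e$ have a fine moduli space $X'$, an abelian surface, and a derived equivalence turns them into the points of $X'$; see \cite{MYY}. After twisting by a line bundle,
\begin{equation}\label{hc}
v=(-1,0,d_v),\qquad y=(0,L,0),\qquad L\text{ ample}.
\end{equation}
A stable object of phase $1$ is a point or a shifted vector bundle \cite[Lemma 10.1]{Br}. The polystable objects of class $v$ are therefore
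$$N[1]\oplus\cO_{p_1}\oplus\dots\oplus\cO_{p_{d_v}},\qquad N\in\widehat{X'}.$$
The scheme $\mu^{-1}(0)$ is a product of $\C^2$ and of almost-commuting schemes, which are reduced by \cite{GG}. By normality, $\M_v(y)=\widehat{X'}\times\Sym^{d_v}X'$. The nearby generic spaces are $\widehat{X'}\times X'^{[d_v]}$, parametrizing the objects $N\otimes I_Z[1]$ or $N\otimes I_Z^\vee[1]$. This gives (i) and (ii). Part (iv) follows from (c), because strictly nef bundles on abelian varieties are ample.

\emph{The remaining case.} Parts (i) and (iii) follow from the local model and Lemma \ref{graph}. The symplectic form trivializes the dualizing sheaf. By (a) and (iii), nearby spaces share a dense open set. Irreducibility then follows from (b) if $v$ is primitive. Otherwise no class is of Hilbert-Chow type, so we may move $y$ to a Gieseker chamber and apply \cite[Theorem 4.4]{KLS}.

In (iv), the bundle descends because $\langle y,c_i\rangle=0$ for all stable factors. Write $2y=y_++y_-$ with $y_\pm$ rational, generic and near $y$. Products of sections of high powers of $\lambda_{y_+}$ and $\lambda_{y_-}$ are sections of a power of $\lambda_y$ on the stable locus. They extend by normality, so $\lambda_y$ is big. It is semiample by the base point free theorem on $\M_v(y_+)$, and hence ample on $\M_v(y)$ by (c).
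\end{proof}

\subsection{Theta bundles}
From now on we set
$$x=w^\vee\in\Pos(v),\qquad a=d_v,\qquad b=d_w,\qquad\sigma=\sigma_x,$$
and the letter $W$ denotes an object of class $x$. We write $\st_v,\M_v$ for $\st_v(x),\M_v(x)$. We write $\st_x,\M_x$ for the stack and the space of $\sigma$-semistable objects of class $x$ and phase $\frac12$. Thus $\M_x\cong\M_w$ and $\Theta=\lambda(\cW,\cV)$.

Comparing phases and using Serre duality shows that $\RHom(W,V)$ lies in degrees $0$ and $1$. This defines the section $\theta$, and we denote its restrictions by $\theta_W$ and $\theta_V$. Rotating $\sigma$ by a quarter turn replaces $(v,x)$ by $(x,-v)$ and $(V,W)$ by $(W,V[-1])$. It preserves $\theta$ by Serre duality, so the two vectors play symmetric roles.

Let $\K_v(y)$ be a fiber of $\alb:\M_v(y)\to A$. The group $A$ acts by translation and tensor product, and $\alb(gV)=\alb(V)+\Psi_v(g)$ for an isogeny $\Psi_v$ of degree $a^4$; see \cite[Lemma 4.3]{Y1} and \cite{MO1}. So the action map
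$$\pi:\K_v(y)\times A\to\M_v(y)$$
is the pullback of $\Psi_v$ under $\alb$. Parts (ii) and (iii) of the next lemma are in \cite{MO1,O} for primitive vectors. Part (iv) is an instance of continuous global generation \cite{PP}.

\begin{lemma}\label{theta}
Assume in (ii)--(iv) that $y=x$ or that $y$ is generic.
\begin{itemize}
\item[(i)] For all $y$, the fiber $\K=\K_v(y)$ is irreducible and normal.
\item[(ii)] If $\xi\in K(X)$ has zero Mukai vector, then $\lambda(\xi,\cV)=\alb^*\mathcal P_{\alb(\xi)}$. Hence \eqref{split} holds, and $\lambda_x|_{\K}$ depends only on $x$.
\item[(iii)] The bundle $\mathbb E_v=\alb_*\lambda_x$ has no higher cohomology on any abelian subvariety $B$, and $h^0(B,\mathbb E_v)=\mu_B\,h^0(\K,\lambda_x)$. The number $\mu_B>0$ depends only on $v,x,B$, and $\mu_A=b^2/a^2$.
\item[(iv)] As $P$ ranges over a dense open subset of $\Pic^0(A)$, the restrictions of the spaces $H^0(\M_v(y),\lambda_x\otimes\alb^*P)$ span $H^0(\K,\lambda_x)$.
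\end{itemize}
\end{lemma}

\begin{proof}
(i) The fiber is normal because $\pi$ is \'etale. For primitive $v$ it is connected by (b) and Proposition \ref{structure}(ii). Let $v=mv_0$ with $v_0$ primitive. By equivariance, the Stein factorization of $\alb$ is a connected \'etale cover of $A$. The map $\M_{v_0}(y)\to\M_v(y)$, $V\mapsto V\oplus V_1^{\oplus(m-1)}$, gives a section of this cover, which is therefore trivial.

(ii) The classes $\xi$ are generated by $[\cO_p]-[\cO_0]$ and $[N]-[\cO]$, with $N\in\widehat X$. For these, the claim is the universal property of the Poincar\'e bundle, applied to $\det\cV$ and $\det\fm(\cV)$ respectively. Here $\mathcal P$ pairs, up to sign, the $X$-coordinate of each factor of $A\times A$ with the $\widehat X$-coordinate of the other. The see-saw theorem gives \eqref{split}.

(iii) By (ii) and see-saw, $\pi^*\lambda_x=\lambda_x\boxtimes L_A$. So $\Psi_v^*\mathbb E_v=H^0(\K,\lambda_x)\otimes L_A$. Also by (ii), $t_g^*L_A\otimes L_A^{-1}=\Psi_v^*\mathcal P_{-\Psi_x(g)}$. Thus the numerical class of $L_A$ is independent of $y$, and $\chi(L_A)^2=a^4b^4$. Taking $y=x$ shows that $L_A$ is ample. The claim follows, with $\mu_B=\chi(\Psi_v^{-1}B,L_A)/a^4$.

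(iv) The space $H^0(\K,\lambda_x)\otimes H^0(A,L_A\otimes\Psi_v^*P)$ is the sum of the spaces $H^0(\M_v(y),\lambda_x\otimes\alb^*P')$ over the finitely many $P'$ with $\Psi_v^*P'=\Psi_v^*P$. For general $P$, all these $P'$ lie in the given open set, and $L_A\otimes\Psi_v^*P$ has a section not vanishing at $0$. Now restrict to $\K\times0$.
\end{proof}

By \eqref{split}, two points of $\M_v$ lie in the same fiber of $\alb$ exactly when they define the same line bundle on $\M_x$. The fibers are therefore preserved by derived equivalences.

\section{Extensions by a general complex}\label{s3}

In this section stability refers to $\sigma$, and exact sequences are taken in the heart of objects with phases in $(0,1]$. Set
$$u=x-v,\qquad u^2=2a+2b,\qquad Z(u)=2a+2bi.$$

\begin{proposition}\label{curve}
Assume that $x$ is not of Hilbert-Chow type for $v$. There is a stable object $U$ of class $u$ and phase in $(0,\frac12)$ with the following properties.
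\begin{itemize}
\item[(i)] The locus $C=\{V\in\st_v:\Ext^1(V,U)\neq0\}$ consists of stable objects, and has dimension at most $1$ in $\M_v$.
\item[(ii)] In every nonsplit extension $0\to U\to W\to V\to0$ with $V\in\st_v$, the object $W$ is semistable.
\end{itemize}
\end{proposition}

\begin{proof}
A class $e$ with $\langle e,u\rangle=1$ and $Z(e)\in\mathbb RZ(u)$ has $\langle e,x\rangle=b/(a+b)$, so it is not integral. Hence stable objects of class $u$ exist, by Proposition \ref{structure}(iii).

Let $\mathcal F$ be a family of stable objects over a smooth base $S$. Up to a universal constant, the pullback $\omega_{\mathcal F}$ of the symplectic form is the component of $\mathrm{ch}_2(\mathcal F)$ in $H^0(\Omega^2_S)\otimes H^2(\cO_X)$; see \cite[Chapter 10]{HL}. Therefore
\begin{equation}\label{iso}
\sum\pm[\mathcal F_i]=0\ \text{ in }K(X\times S)\quad\Longrightarrow\quad\sum\pm\,\omega_{\mathcal F_i}=0.
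\end{equation}
The configurations of stable objects and exact sequences considered below vary in countably many families with smooth bases. Each base maps to the product of the moduli spaces of its stable objects, and its image projects to the moduli space for $u$. We take $U$ very general. Then every family in which $U$ occurs dominates that moduli space, and the fiber of its image over $U$ has the generic dimension.

\emph{Step 1. The only stable quotient of $U$ of phase less than $\frac12$ is $U$.} Suppose there is another. Together with the stable factors of the kernel, it gives $u=c_1+\dots+c_m$ with $m\geq2$ and all phases in $(0,\frac12)$. So $Z(c_j)=q_j+ir_j$ for positive integers with $\sum q_j=2a$ and $\sum r_j=2b$. Since $\ker Z$ is negative definite,
$$c_j^2\leq\frac{q_j^2}{2a}+\frac{r_j^2}{2b}.$$
Since $2a-q_j\geq m-1$, we have
$$\sum\frac{q_j^2}{2a}=2a-\sum\frac{q_j(2a-q_j)}{2a}\leq2a-(m-1),$$
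and similarly for the $r_j$. Hence $\sum(c_j^2+2)\leq u^2+2$. Comparing ranks of forms in \eqref{iso} gives the opposite inequality. Equality forces $q_j=r_j=1$ for all $j$, so $m=2a=2b$ and $c_j^2=2/m$. This is not an even integer, a contradiction.

\emph{Step 2. Let $0\to U\to W'\to V'\to0$ be nonsplit, with $V'$ stable of phase $1$. If $W'$ has a stable quotient $F$ of phase less than $\frac12$, then $W'=F$.} As $\Hom(V',F)=0$, the image of $U$ in $F$ is nonzero. This image has a stable quotient of phase less than $\frac12$, so $U\to F$ is injective by Step 1. The kernel of $W'\to F$ then embeds in $V'$, which is a simple object of the heart. The extension does not split, so the kernel is zero.

\emph{Step 3. The locus $C$ consists of stable objects.} Otherwise $\Ext^1(V',U)\neq0$ for a proper stable factor $V'$ of some $V\in\st_v$. Let $v'$ be its class. A nonsplit extension $W'$ has $\mathrm{Re}\,Z(W')=\langle v,v-v'\rangle>0$, so it has a stable quotient of phase less than $\frac12$. By Step 2, $W'$ is stable. By \eqref{iso}, the triples $(U,V',W')$ fill an isotropic subvariety, of dimension at least $2p(u)$, in a product of three symplectic manifolds. Thus
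$$2p(u)\leq p(u)+p(v')+p(u+v').$$
As $\langle x,v'\rangle=0$, this says $\langle v',v-v'\rangle\leq1$, which contradicts Lemma \ref{graph}.

\emph{Step 4. Conclusion.} An unstable $W$ as in (ii) would have a proper stable quotient of phase less than $\frac12$. This is excluded by Steps 2 and 3. Finally, apply \eqref{iso} to $U$, $V$ and the stable factors of $W$, of classes $c_j$. By Lemma \ref{graph}, the pairs $(U,V)$ in any one family fill a variety of dimension at most
$$p(u)+p(v)+\sum p(c_j)\leq p(u)+p(v)+p(x)=2p(u)+1.$$
Hence $\dim C\leq1$.
\end{proof}

\section{The duality isomorphism}

\subsection{Reformulation}
We deduce Theorem \ref{t1} from the following statement.

\begin{proposition}\label{span}
For every fiber $\K$ of $\alb:\M_v\to A$, the sections $\theta_W|_\K$ with $W\in\M_x$ span $H^0(\K,\lambda_x)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t1}]
The proposition says that $\mathsf D$ is injective. By Lemma \ref{theta}(iii),
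\begin{equation}\label{dims}
h^0(\K_v,\Theta_w)\leq h^0(\M_x,\Theta_v)=\frac{a^2}{b^2}\,h^0(\K_x,\Theta_v).
\end{equation}
The symmetric inequality forces equality, so $\mathsf D$ is an isomorphism for every fiber.

By \eqref{split}, $\theta$ defines a morphism of vector bundles on $A$,
$$\mathbb E_v^\vee\to\mathbf Rp_{1*}(p_2^*\mathbb E_x\otimes\mathcal P),\qquad\mathbb E_x=\alb_*\Theta_v.$$
Its fibers are the maps $\mathsf D$, so it is an isomorphism. Let $d=\dim B$. Restricting to $B$ and taking $H^d$ gives
$$H^0(B,\mathbb E_v)^\vee\cong H^d(B\times A,\,p_2^*\mathbb E_x\otimes\mathcal P).$$
The Fourier-Mukai transform of $\cO_B$ is $H^d(\cO_B)\otimes\cO_{B^\perp}[-d]$. So restriction to $B\times B^\perp$ identifies the right side with $H^d(\cO_B)\otimes H^0(B^\perp,\mathbb E_x)$. The composite is contraction with $\theta|_{B\times B^\perp}$, which is $\mathsf D_B$.

It remains to find the dimensions. Fix a generic $y\in\Pos(v)$, and let $x$ be a primitive class in its chamber with $b\geq3$. Then $\K_x$ has a resolution of generalized Kummer type, on which $\Theta_v$ is big and nef of square $2a$. The Riemann-Roch formula for such manifolds \cite[\S3]{MO1} gives $h^0(\K_x,\Theta_v)=\nu(b,a)$. By Kodaira vanishing and the equality in \eqref{dims},
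$$\chi(\K_v(y),\lambda_x)=\nu(a,b)=a\binom{a+b-1}{a-1}.$$
Both sides are polynomial in $x$, and the classes considered are Zariski dense in $v^\perp$. So the formula holds for all $x$. Given any integral $x\in\Pos(v)$, take $y$ near $x$. Kawamata-Viehweg vanishing and Proposition \ref{structure} give $h^0(\K_v,\lambda_x)=\nu(a,b)$.

For $\mathsf D^\pm$, we have $\mu_B=\chi(L^\pm)/a^2$ for primitive vectors by the calculation in \cite{MO1}. Replacing $(v,x)$ by $(mv,m'x)$ multiplies both sides by $(m'/m)^2$, so this holds in general.
\end{proof}

\subsection{The Hilbert-Chow case}
We first prove Proposition \ref{span} when $v$ and $x$ are as in \eqref{hc}. The fiber $\K$ lies in $\{N\}\times\Sym^aX'$ for some $N$. Let $f$ be a nonzero section of a line bundle $L'$ numerically equivalent to $L$. On the normalization of each component of $\mathrm{div}f$, choose a line bundle whose twist by $N^{-1}$ has no cohomology. Let $W$ be the sum of their pushforwards, taken with the multiplicities of $\mathrm{div}f$. Then $W$ has class $x$, and up to a nonzero constant
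$$\theta_W(N[1]\oplus\cO_{p_1}\oplus\dots\oplus\cO_{p_a})=f(p_1)\cdots f(p_a).$$
The torsion sheaf $W$ lies in the heart, and it is semistable. Indeed, a stable quotient $F$ of phase less than $\frac12$ would have $\chi(F,V)>0$ and $\Ext^2(F,V)=0$. This would give $\Hom(W,V)\neq0$ for all $V\in\st_v$, contrary to the formula.

The sections $f^{\otimes a}$ span $\Sym^aH^0(L')$, which is the space of all sections of the corresponding bundle on $\Sym^aX'$. Letting $L'$ vary, we conclude by Lemma \ref{theta}(iv).

\subsection{Derived structures}
For the rest of the section, $x$ is not of Hilbert-Chow type for $v$. After a twist and a Fourier-Mukai transform, we may assume $\rk v\neq0$. Set $n=v^2\geq2$, so that $\dim\M_v=n+2$.

Let $\Lambda=\C[\epsilon]$, with $\epsilon$ in cohomological degree $-1$. A nonzero class $\beta\in H^2(\cO_X)$ defines a deformation $\mathcal L$ of $\cO_X$ over $\Spec\Lambda$. We use two derived stacks. The first is
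$$\mathbf N=\st_v\times\Spec\Lambda,\qquad\text{with the family }\cV'=\cV\otimes\mathcal L.$$
The second is the derived moduli stack $\mathbf M_x$ with truncation $\st_x$ \cite{TV}.

\begin{lemma}\label{lift}
Consider a line bundle on $\mathbf N$ or $\mathbf M_x$ whose classical restriction descends to an ample bundle on $\M_v$ or $\M_x$. Its cohomology lies in degrees $-1$ and $0$, and its $H^0$ restricts isomorphically to the classical space of sections.
\end{lemma}

\begin{proof}
Each stack maps to $\Spec\Lambda$ with derived fiber equal to its truncation. This is clear for $\mathbf N$. For $\mathbf M_x$, note that tensoring with $\mathcal L$ identifies the derived Picard stack with the product of the classical Picard stack and $\Spec\Lambda$, as one checks on tangent complexes. So the determinant gives a map $\mathbf M_x\to\Spec\Lambda$. Its derivative is the trace $\Ext^2(W,W)\to H^2(\cO_X)$ \cite{STV}, which is surjective by Serre duality. The fiber is thus quasi-smooth of virtual dimension $x^2+1$. Its truncation has this dimension by Proposition \ref{structure}(i), so the fiber is classical.

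In both cases we obtain a triangle $\cO_{\mathrm{cl}}[1]\to\cO\to\cO_{\mathrm{cl}}$. The claim follows from Kodaira vanishing on the good moduli space.
\end{proof}

Projection to the coefficient of $\epsilon$ defines a trace
$$\mathrm{tr}:H^{n+1}(\mathbf N,\cO)\to H^{n+2}(\M_v,\cO)=\C.$$

\subsection{A local calculation}
Fix a stable $V_0\in\st_v$, and set
$$G=\RHom(\cV',V_0)[1],\qquad D=\det G=\lambda(\cV',V_0)\qquad\text{on }\mathbf N.$$
A nonzero map in either direction between $V_0$ and an object of $\st_v$ is an isomorphism. So away from $V_0$, the complex $G$ is a vector bundle of rank $n$, and $\bigwedge^nG=D$.

Let $(R,\mathfrak m)$ be the completed local ring of $\M_v$ at $V_0$, which is regular of dimension $n+2$. Over $R'=R[\epsilon]$, consider the complex
$$S_n=\Sym^n(G[1])=(\textstyle\bigwedge^nG)[n].$$

\begin{lemma}\label{local}
We have $H^0(S_n)=\Ext^2(V_0,V_0)^{\otimes n}=\C$, and a generator has nonzero restriction to the punctured spectrum.
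\end{lemma}

\begin{proof}
A minimal model of $G[1]$ over $R'$ has generators $\xi$, $\eta_1,\dots,\eta_{n+2}$ and $\zeta$, of degrees $0$, $-1$ and $-2$. They correspond to bases of $\Ext^2$, $\Ext^1$ and $\Hom$ from $V_0$ to itself. For degree reasons,
$$d\eta_i=z_i\xi,\qquad d\zeta=\sum z_i'\eta_i+h\epsilon\xi,\qquad z_i,z_i'\in\mathfrak m,\quad h\in R.$$
The linear parts of $z_i$ and $z'_i$ are given by Yoneda products with the tangent space $\Ext^1(V_0,V_0)$. By Serre duality, both sequences generate $\mathfrak m$. Modulo $\mathfrak m$, the element $h$ is given by $\pm\beta\cdot\mathrm{id}_{V_0}$, whose trace is $\pm\rk(v)\beta\neq0$. So $h$ is a unit.

Write $S=R'[\xi,\eta,\zeta]=\bigoplus S_j$ for the symmetric algebra. The cokernel of the injection $\xi:S_{j-1}\to S_j$ lies in degrees $\leq-j$. Hence, for $0\leq i\leq n-1$, the group $H^{-i}(S_n)$ is the weight $n$ part of $H^{-i}(S[\xi^{-1}])$. Once $\xi$ is inverted, the $\eta_i$ form the Koszul resolution of $R/\mathfrak m$. So $S[\xi^{-1}]$ is quasi-isomorphic to $\C[\xi^{\pm1},\epsilon,\zeta]$ with
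$$d(\zeta^k)=k\,h(0)\,\epsilon\,\xi\,\zeta^{k-1},$$
and thus to $\C[\xi^{\pm1}]$. We conclude that
$$H^0(S_n)=\C\xi^n,\qquad H^{1-n}(S_n)=0.$$

The complex $(G[1])^\vee[2]$ has a minimal model of the same form, with $z_i$ and $z'_i$ exchanged. So $H^{1-n}(S'_n)=0$ for its $n$th symmetric power $S_n'$. As $\RHom_R(R',R)=R'[-1]$, we have
$$\RHom_R(S_n,R)=S_n'[-2n-1].$$
By local duality, $H^0_{\mathfrak m}(S_n)$ is dual to $\Ext^{n+2}_R(S_n,R)=H^{1-n}(S_n')=0$. This proves the lemma.
\end{proof}

The restriction of $\xi^n$ is a class in $H^n(D)$ on the punctured spectrum. Its boundary is a nonzero class
$$\rho\in H^{n+1}_{V_0}(\mathbf N,D)\cong\epsilon\,H^{n+2}_{\mathfrak m}(R).$$
It is killed by $\mathfrak m$, so it spans the socle. By Serre duality, the socle maps isomorphically to $H^{n+2}(\M_v,\cO)$. Hence there is a nonzero element $c(V_0)\in\lambda(V_0,V_0)$ such that
\begin{equation}\label{point}
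\mathrm{tr}(s\rho)=c(V_0)\,s(V_0)
\end{equation}
for every local section $s$ of $D^{-1}$. The lines $\lambda(V_0,V_0)$ form the anticanonical bundle of the stable locus. We trivialize it, and regard $c$ as a function with values in $\C^*$. No regularity of this function will be needed.

\subsection{The residue formula and the proof of Proposition \ref{span}}
Choose $U$ as in Proposition \ref{curve}. Since $\dim C\leq1$, after replacing $U$ by $gU$ for a general $g\in A$ we have $C\cap\K=\emptyset$. For $V_0\in\K$, the ample line bundles
$$\Theta_U=\lambda(U\oplus V_0,\cV)\ \text{ on }\M_v,\qquad\Theta_v=\lambda(\cW,V_0)\ \text{ on }\M_x$$
do not depend on $V_0$, and $\Theta_U|_\K\cong\lambda_x$, by Lemma \ref{theta}(ii).

\begin{lemma}\label{residue}
There is a bilinear form $\mathsf B$ on $H^0(\M_v,\Theta_U)\times H^0(\M_x,\Theta_v)$ such that
$$\mathsf B(s,\theta_{V_0})=c(V_0)\,s(V_0)$$
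for all $s$ and all stable $V_0\in\K$. Both sides lie in the fiber of $\lambda_x$ at $V_0$.
\end{lemma}

\begin{proof}
\emph{The space of extensions.} On $\mathbf N$, the complex
$$Q=(\RHom(\cV',U)[1])^\vee$$
has amplitude $[-1,0]$ and rank $-n$. Let $q:\mathbf P\to\mathbf N$ be its derived projectivization, which is supported over $C$. It carries a universal extension $U(1)\to\cW\to\cV'$. By Proposition \ref{curve}(ii), this defines a morphism $f:\mathbf P\to\mathbf M_x$.

Locally $Q=[Q_1\to Q_0]$, with ranks $k+n$ and $k$, and $\mathbf P$ is the derived zero locus of $Q_1\to\cO(1)$ in a $\mathbb P^{k-1}$-bundle. Push forward the Koszul complex with terms $\bigwedge^jQ_1(n-j)$. The terms with $j\leq n$ give $\Sym^nQ$. The only other contribution comes from $j=n+k$, and it is a line bundle in degree $-n-1$. So the natural map $\Sym^nQ\to\mathbf Rq_*\cO(n)$ fits in a triangle
\begin{equation}\label{serre}
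J[n]\to\Sym^nQ\to\mathbf Rq_*\cO(n)\xrightarrow{\ \delta\ }J[n+1]
\end{equation}
with $J$ a line bundle; compare \cite{J}. Away from $C$ we have $Q=F[1]$, where $F=\RHom(U,\cV')$ is a vector bundle of rank $n$, and $J=\det F$. The locus $C$ is contained in the smooth locus and has codimension at least $2$. So the classical restriction of $J$ is $\lambda(U,\cV)^{-1}$ everywhere, and that of $(J\otimes D)^{-1}$ is $\Theta_U$.

\emph{The pairing.} Let $V_0\in\K$ be stable. As $V_0\notin C$, the complex $E=\RHom(U,V_0)$ is a vector space of dimension $n$. The universal extension gives
$$f^*\lambda(\cW,V_0)=q^*D(n)\otimes\det E^{-1}.$$
By Lemma \ref{lift}, sections $s$ of $\Theta_U$ and $t$ of $\Theta_v$ lift uniquely to sections of $(J\otimes D)^{-1}$ on $\mathbf N$ and of $\lambda(\cW,V_0)$ on $\mathbf M_x$. Define
$$\mathsf B_{V_0}(s,t)=\mathrm{tr}\big(s\cdot\delta(f^*t)\big)\in\det E^{-1}.$$

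This construction works for the universal family $\cV_0$ over the stack $T$ of stable objects in $\K$. Indeed, the triangle in the proof of Lemma \ref{lift} shows that the direct images on $T$ have locally free cohomology, equal in degree $0$ to the classical direct images. By see-saw,
$$\lambda(U\oplus\cV_0,\cV)=\mathcal A\boxtimes\Theta_U,\qquad\lambda(\cW,\cV_0)=\lambda_x\boxtimes\Theta_v$$
for a line bundle $\mathcal A$ on $T$. Restricting the first identity to the diagonal gives $\mathcal A\otimes\lambda_x=\det E^{-1}$. So the $\mathsf B_{V_0}$ form a bilinear pairing with coefficients in $H^0(T,\cO)$. This ring is $\C$, since $\K$ is normal, irreducible and projective, and its strictly semistable locus has codimension at least $2$. We obtain a single form $\mathsf B$.

\emph{The residue calculation.} Fix $V_0$ and a basis of $\det E$. Composition of morphisms gives $E\otimes Q^\vee\to G$, that is, a map $E\to Q\otimes G$. Its $n$th exterior power yields
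$$\kappa\in H^0(\mathbf N,\ \Sym^nQ\otimes\textstyle\bigwedge^nG).$$
On the complement of $C\sqcup\{V_0\}$, this is a class in $H^n(J\otimes D)$. Its boundary has two components
$$\partial_C\in H^{n+1}_C(\mathbf N,J\otimes D),\qquad\partial_0\in H^{n+1}_{V_0}(\mathbf N,J\otimes D),$$
whose images in $H^{n+1}(\mathbf N,J\otimes D)$ add up to zero. We compute both, up to nonzero constants depending only on $n$.

Near $C$, the complex $G$ is a vector bundle. On $\mathbf P$ we have $\RHom(\cW,V_0)=[E(-1)\to G]$, so $f^*\theta_{V_0}$ is the determinant of $E(-1)\to G$. This is the image of $\kappa$ under the middle map of \eqref{serre}, tensored with $D$. The third term of \eqref{serre} is supported on $C$. Comparing the long exact sequence of \eqref{serre} with that of local cohomology therefore gives $\partial_C=\pm\delta(f^*\theta_{V_0})$.

Near $V_0$ we have $Q=F[1]$, and $\kappa$ lies in $J\otimes H^0(S_n)$. There it is the determinant of the map
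$$E\to F|_{V_0}\otimes\Ext^2(V_0,V_0),$$
which is the Serre duality isomorphism. So $\partial_0=\rho$, under the identification $J|_{V_0}=\det E$.

Now multiply by $s$, take traces, and use \eqref{point}. After rescaling $\mathsf B$ by a constant, we obtain the stated formula.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{span}]
Let $I\subset H^0(\K,\lambda_x)$ be the span of the $\theta_W$. As a function of $V_0$, the expression $\mathsf B(s,\theta_{V_0})$ is the contraction of $\theta$ with a linear form on $H^0(\M_x,\Theta_v)$. Evaluations at points span all such forms, so this section belongs to $I$. By Lemma \ref{residue}, $c\cdot s$ agrees with an element of $I$ on the stable locus of $\K$.

The function $c$ does not depend on $U$. Replacing $U$ by $gU$ twists $\Theta_U$ by $\alb^*\mathcal P_{\Psi_x(g)}$, and $g$ may vary in a dense open set. By Lemma \ref{theta}(iv), multiplication by $c$ maps all of $H^0(\K,\lambda_x)$ into $I$. This linear map is injective, because $c$ vanishes nowhere. Hence $I=H^0(\K,\lambda_x)$.
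\end{proof}

\section{Gieseker moduli spaces}

\subsection{A path of stability conditions}
By \eqref{hyp}, there is a rational multiple $\gamma$ of $H$ whose slope lies strictly between $-\mu_H(w)$ and $\mu_H(v)$. Here sheaves of rank zero have slope $+\infty$; at most one of $v,w$ has rank zero. Let $\tau$ be the stability condition with central charge $\langle e^{\gamma+ikH},\,\cdot\,\rangle$, for an integer $k\gg0$. In this limit Bridgeland and Gieseker stability agree \cite[\S14]{Br}, \cite[\S6]{T}, \cite{Y2}, and derived duality changes the sign of $\gamma$. So the $\tau$-semistable objects of classes $v$ and $x$ are the sheaves of $\mathfrak M_v$ and the duals of the sheaves of $\mathfrak M_w$. The first phase exceeds the second by a number in $(0,1)$.

Use the action of $\widetilde{GL}{}_2^+(\mathbb R)$ to normalize $Z_\tau(v)=-2a$ and $Z_\tau(x)=2bi$. Then $\tau$ is the endpoint $\tau_1$ of a path with central charges
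$$Z_t=\langle-v+tz'+i(x+tz),\,\cdot\,\rangle,\qquad0\leq t\leq1,$$
where $z,z'$ are rational and orthogonal to $v$ and $x$. The planes remain positive because $\{v,x\}^\perp$ is negative definite. We have $\tau_0=\sigma$, and the moduli space of class $v$ at time $t$ is $\M_v(y_t)$, where $y_t=x+tz$. The class $y_1$ is generic.

If $e$ is isotropic with $0<\langle e,v\rangle\leq a$, then $e^\perp$ is a wall. In the large volume limit, phases are ordered by reduced Hilbert polynomials, so $\langle e,y_1\rangle$ has the sign of $-\chi(e\cdot h_v)$. Also $\langle e,y_0\rangle=-\chi(e\cdot w)$. Thus $\mathcal E_k(v,w)$ consists of those $e$ with $\langle e,v\rangle=k\leq a$ whose wall is crossed at some $t\in(0,1)$. By derived duality, the same holds with $v$ and $w$ exchanged.

\subsection{The rank}

\begin{proof}[Proof of Theorem \ref{t2}(i) and (ii)]
Suppose that $\theta(W,V)\neq0$. We claim that $V$ and $W$ are $\tau_t$-semistable for all $t$; this is a variant of an observation of Faltings \cite{F}. Let $t_0$ be the least time such that both are semistable on $[t_0,1]$, and assume $t_0>0$. By symmetry, we may assume that $V$ is unstable just below $t_0$. At time $t_0$ it then has a subobject $V_1$ of phase $1$ with $\mathrm{Im}\,Z_t(V_1)<0$ for $t<t_0$. Taking $t=0$ gives $\chi(W,V_1)>0$. Comparing phases at $t_0$ shows that $\RHom(W,V_1)$ lies in degrees $0$ and $1$. So $0\neq\Hom(W,V_1)\subset\Hom(W,V)$, a contradiction.

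At any $t\in(0,1)$, the object $V$ is thus semistable on both sides of $t$, so its stable factors at $t$ are orthogonal to $x$. On the wall of a class $e\in\mathcal E_1(v,w)$, however, every semistable object has a factor of class $e$, by the proof of Proposition \ref{structure}. Since $\langle e,x\rangle\neq0$, this proves (i).

Now assume that both sets $\mathcal E_1$ are empty. By Proposition \ref{structure}(iii), the spaces $\M_v(y_t)$ for $0<t\leq1$ share a dense $A$-invariant open set. For small $t$ they map birationally to $\M_v$. The same holds for $x$, and the sections $\theta$ agree on these open sets. An $A$-invariant dense open set is dense in every fiber of $\alb$. The rank of a tensor of sections is unchanged by restriction to dense open sets, so (ii) follows from Theorem \ref{t1}.
\end{proof}

\subsection{Crossing the walls}
Let $t_0\in(0,1)$ be a time at which a wall is crossed. Write $\K_0=\K_v(y_{t_0})$, and $\K_0^s$ for its stable locus. Write $\K'$ and $\K''$ for the fibers just before and just after $t_0$. Both map birationally to $\K_0$.

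\begin{lemma}\label{mono}
We have $h^0(\K',\lambda_x)\leq h^0(\K'',\lambda_x)$. If $y_{t_0}$ is not of Hilbert-Chow type, then $h^0(\K'',\lambda_x)=h^0(\K_0^s,\lambda_x)$. Moreover, for every generic $y$ and every integral $x'\in\Pos(v)$,
$$h^0(\K_v(y),\lambda_{x'})\geq\nu(a,d_{x'}).$$
\end{lemma}

\begin{proof}
By fact (c) of Section \ref{setting}, $\lambda_x$ is nef over $\K_0$ on $\K'$, and its inverse is nef over $\K_0$ on $\K''$. The two bundles agree over an open subset of $\K_0$ whose complement has codimension at least $2$. Away from the Hilbert-Chow case, this subset is $\K^s_0$. In the Hilbert-Chow case it is the locus of reduced cycles, where the families $I_Z$ and $I_Z^\vee$ have the same class in $K$-theory.

On a common resolution, the second bundle is therefore the twist of the first by an exceptional divisor $\Delta$, with $-\Delta$ nef over $\K_0$. The negativity lemma \cite[Lemma 3.39]{KM} shows that $\Delta$ is effective, which proves the first claim. Applied to the divisor on $\K''$ of a section over $\K^s_0$, the same lemma proves the second.

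For the last claim, apply the first along the segment from $x'$ to a rational class in the chamber of $y$. Near $x'$ the dimension is $\nu(a,d_{x'})$, by Theorem \ref{t1}.
\end{proof}

From now on we assume $\mathcal E_1(v,w)=\emptyset$, so that $y_{t_0}$ is not of Hilbert-Chow type.

\begin{lemma}\label{nojump}
Suppose that $|\langle e,x\rangle|=1$ for all $e\in\mathcal E_2(v,w)$ orthogonal to $y_{t_0}$. Then $h^0(\K',\lambda_x)=h^0(\K'',\lambda_x)$.
\end{lemma}

\begin{proof}
By Lemmas \ref{theta}(iii) and \ref{mono}, it suffices to show that sections of $\lambda_x$ on the stable locus extend to $\st_v(y_{t_0})$. This stack is Cohen-Macaulay, so we may ignore subsets of codimension $2$.

By \cite[Corollary 6.4]{CB2} and the local model, the objects whose distinct stable factors have classes $c_1,\dots,c_m$ form a locus of codimension at least $p(v)-\sum p(c_i)$. By Lemma \ref{graph}, for strictly semistable objects this number is at least $2$, unless all multiplicities are $1$ and the graph is a cycle. In that case the local model is the product of an affine space with
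$$Y=\{\alpha_1\beta_1=\dots=\alpha_m\beta_m\}\subset\C^{2m},$$
modulo $(\C^*)^m$. Here the arrows $\alpha_i$ go around the cycle, and the $\beta_i$ go the opposite way. The bundle $\lambda_x$ corresponds to the character with exponents $\langle x,c_i\rangle$, up to sign.

Let $c$ be the sum of the classes along an arc of the cycle. Then $\langle c,v-c\rangle=2$, so $c^2(v-c)^2\leq4$. Either $c=v/2$, or one of $c$ and $v-c$ is isotropic and pairs to $2$ with $v$. In each case, $|\langle x,c\rangle|\leq1$.

A semi-invariant function on the stable locus of $Y$ is a sum of monomials
$$(\alpha_1\beta_1)^l\,\alpha_1^{k_1}\cdots\alpha_m^{k_m},\qquad l,k_i\in\mathbb Z,$$
each of which is regular on that locus. The differences $k_i-k_j$ are the numbers $\pm\langle x,c\rangle$. So the $k_i$ are all nonnegative or all nonpositive. The divisors $\{\beta_1=\dots=\beta_m=0\}$ and $\{\alpha_1=\dots=\alpha_m=0\}$ both meet the stable locus. Regularity along them gives $l\geq0$ and $l+\sum k_i\geq0$. If all $k_i\geq0$, the monomial is regular on $Y$. If all $k_i\leq0$, it equals $(\alpha_1\beta_1)^{l+\sum k_i}\prod\beta_i^{-k_i}$, and is regular as well. The extension property passes to $\st_v(y_{t_0})$ by \'etale base change on the quotients.
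\end{proof}

\begin{lemma}\label{jump}
If $e\in\mathcal E_2(v,w)$ is orthogonal to $y_{t_0}$, then
$$h^0(\K'',\lambda_x)\geq\nu\big(a,\ b+a(|\langle e,x\rangle|-1)\big).$$
\end{lemma}

\begin{proof}
We first show that $\lambda_{v-ae}$ is trivial on $\K_0^s$. The class $e$ is primitive, since $y_{t_0}$ is not of Hilbert-Chow type. The stable objects $E$ of class $e$ form an abelian surface $X'$, whose twisted derived category is equivalent to $\mathbf D(X)$; see \cite{MYY}. For stable $V$ of class $v$, the complex $\RHom(E,V)$ is two-dimensional and lies in degree $1$. So the universal family over the stack of objects in $\K^s_0$ becomes a family $\mathcal F$ of twisted rank $2$ bundles on $X'$. Fix a member $F_1$, corresponding to $V_1$.

By the proof of Lemma \ref{theta}(ii), the line bundle $\mathcal N=\lambda(E,\cV)=\det\mathcal F|_E$ is independent of $E$. Hence the map $\K_0^s\to\Pic^0(X')$ defined by $\det\mathcal F\otimes\det F_1^{-1}$ pulls back all degree zero line bundles to trivial ones. It is then constant on smooth complete curves. Such curves join general pairs of points of $\K_0^s$, so the map is constant. Thus $\det\mathcal F\otimes\det F_1^{-1}$ is the pullback of $\mathcal N$.

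It follows that $F_1^\vee\otimes\mathcal F$ has a nondegenerate symmetric form with values in $\mathcal N$. Away from $V_1$, Serre duality gives a nondegenerate skew form on the rank $2a$ bundle $\Ext^1(V_1,\cV)$, again with values in $\mathcal N$. Its Pfaffian identifies $\lambda(V_1,\cV)$ with $\mathcal N^a$. This identification extends over $V_1$, as $\dim\K_0=2a-2\geq2$. So $\lambda_{v-ae}$ is trivial.

We have $(v-ae)^2=-2a$. For one choice of sign, the class $x'=x\pm(v-ae)$ lies in $\Pos(v)$ and has $d_{x'}=b+a(|\langle e,x\rangle|-1)$. By Lemma \ref{mono},
$$h^0(\K'',\lambda_x)=h^0(\K^s_0,\lambda_x)=h^0(\K^s_0,\lambda_{x'})\geq h^0(\K'',\lambda_{x'})\geq\nu(a,d_{x'}).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(iii)]
By part (ii) and Lemma \ref{theta}(iii), $\mathsf D_B$ is an isomorphism exactly when
$$h^0(\K_v(y_1),\lambda_x)=\nu(a,b)$$
and the symmetric equality holds for $w$. Along the path, this dimension starts at $\nu(a,b)$ and never decreases, by Lemma \ref{mono}. If $|\chi(e\cdot w)|=1$ for all $e\in\mathcal E_2(v,w)$, it stays constant by Lemma \ref{nojump}. Otherwise $a\geq2$, so $\nu(a,\cdot)$ is strictly increasing, and Lemma \ref{jump} shows that the dimension exceeds $\nu(a,b)$. The same argument applies to $w$.
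\end{proof}

\begin{thebibliography}{BMOY}
\bibitem[AHH]{AHH} J. Alper, D. Halpern-Leistner, J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
\bibitem[BM1]{BM1} A. Bayer, E. Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).
\bibitem[BM2]{BM2} A. Bayer, E. Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing}, Invent. Math. 198 (2014).
\bibitem[Be]{Be} P. Belkale, \emph{The strange duality conjecture for generic curves}, J. Amer. Math. Soc. 21 (2008).
\bibitem[BS]{BS} G. Bellamy, T. Schedler, \emph{Symplectic resolutions of quiver varieties}, Selecta Math. 27 (2021).
\bibitem[BMOY]{BMOY} B. Bolognese, A. Marian, D. Oprea, K. Yoshioka, \emph{On the strange duality conjecture for abelian surfaces II}, J. Algebraic Geom. 26 (2017), 475--511.
\bibitem[Br]{Br} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
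\bibitem[CB1]{CB1} W. Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001).
\bibitem[CB2]{CB2} W. Crawley-Boevey, \emph{Normality of Marsden-Weinstein reductions for representations of quivers}, Math. Ann. 325 (2003).
\bibitem[D]{D} B. Davison, \emph{Purity and 2-Calabi-Yau categories}, Invent. Math. 238 (2024).
\bibitem[F]{F} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).
\bibitem[GG]{GG} W. L. Gan, V. Ginzburg, \emph{Almost-commuting variety, $\mathcal D$-modules, and Cherednik algebras}, Int. Math. Res. Pap. (2006).
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[J]{J} Q. Jiang, \emph{Derived projectivizations of complexes}, arXiv:2202.11636.
\bibitem[KLS]{KLS} D. Kaledin, M. Lehn, C. Sorger, \emph{Singular symplectic moduli spaces}, Invent. Math. 164 (2006).
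\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[MO1]{MO1} A. Marian, D. Oprea, \emph{Sheaves on abelian surfaces and strange duality}, Math. Ann. 343 (2009); arXiv:0710.0638.
\bibitem[MO2]{MO2} A. Marian, D. Oprea, \emph{On the strange duality conjecture for abelian surfaces}, J. Eur. Math. Soc. 16 (2014); arXiv:1207.5307.
\bibitem[MO3]{MO3} A. Marian, D. Oprea, \emph{The level-rank duality for non-abelian theta functions}, Invent. Math. 168 (2007).
\bibitem[MYY]{MYY} H. Minamide, S. Yanagida, K. Yoshioka, \emph{Some moduli spaces of Bridgeland's stability conditions}, Int. Math. Res. Not. (2014).
\bibitem[O]{O} D. Oprea, \emph{Bundles of generalized theta functions over abelian surfaces}, arXiv:1106.3890.
\bibitem[PP]{PP} G. Pareschi, M. Popa, \emph{Regularity on abelian varieties I}, J. Amer. Math. Soc. 16 (2003).
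\bibitem[P]{P} M. Popa, \emph{Verlinde bundles and generalized theta linear series}, Trans. Amer. Math. Soc. 354 (2002).
\bibitem[STV]{STV} T. Sch\"urg, B. To\"en, G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
\bibitem[T]{T} Y. Toda, \emph{Moduli stacks and invariants of semistable objects on K3 surfaces}, Adv. Math. 217 (2008).
\bibitem[TV]{TV} B. To\"en, M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\bibitem[V]{V} C. Voisin, \emph{Triangle varieties and surface decomposition of hyper-K\"ahler manifolds}, arXiv:1810.11848.
\bibitem[Y1]{Y1} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001).
\bibitem[Y2]{Y2} K. Yoshioka, \emph{Bridgeland's stability and the positive cone of the moduli spaces of stable objects on an abelian surface}, arXiv:1206.4838.
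\end{thebibliography}

\end{document}
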